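\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Det}{\mathcal{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\vX}{\widehat{\X}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\jet}{\mathsf{j}}
\newcommand{\me}[1]{\langle #1\rangle}
\newcommand{\far}{\mathrm{far}}
\newcommand{\near}{\mathrm{near}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\title[Weak--strong uniqueness in EIT]{Weak--Strong Uniqueness in Electrical
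Impedance Tomography and the Rigidity of Reflecting Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two uniqueness theorems for the Calder\'on problem in dimension
$d\geq3$ in which only one of the two conductivities is regular. First, if a
merely measurable, possibly anisotropic conductivity is within a dimensional
constant of the identity in $L^\infty$ and has the Dirichlet-to-Neumann map of
the homogeneous body, then it is a bi-Lipschitz push-forward of the identity.
In this class, reflecting Brownian motion is therefore determined by its
boundary trace process, up to a change of coordinates and of time. Second,
every isotropic conductivity of class $C^2$ is determined among all H\"older
continuous isotropic conductivities, whatever their exponent and contrast.
Both results come from an inequality for a Fredholm determinant of the
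boundary data.
\end{abstract}

\maketitle

\section{Introduction}
We study the inverse boundary value problem for the conductivity equation
\begin{equation}\label{eqn:con}
\nabla\cdot(\kappa\nabla u)=0
\end{equation}
in a bounded Lipschitz domain $D\subset\R^d$, $d\geq3$, when $\kappa$ has
little or no regularity. Calder\'on \cite{Calderon} asked whether the
Dirichlet-to-Neumann map $\Lambda_\kappa$ determines $\kappa$. Piiroinen and
Simon \cite{PS1}, extending work of Hsu \cite{Hsu}, recast this as the problem
of recovering a reflecting diffusion from its trace on the boundary, and they
proposed measurable conductivities in dimension $d\geq3$ as the target. The
basic instance, which they formulate for the disk in \cite{PS2}, is the
following: \emph{Is reflecting Brownian motion the only reflecting diffusion
with its boundary process?} In physical terms, one asks whether an
inhomogeneity with bounded, uniformly elliptic conductivity can be perfectly
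invisible for any reason other than a change of variables.

In the plane, uniqueness for measurable conductivities is due to Astala and
P\"aiv\"arinta \cite{AP} and, up to a change of variables in the anisotropic
case, to Astala, Lassas and P\"aiv\"arinta \cite{ALP}. In three dimensions it
fails: a recent preprint of OpenAI \cite{OAIrough} constructs two different
bounded, uniformly positive, isotropic conductivities with the same
Dirichlet-to-Neumann map. The question which remains is whether a rough body
can imitate a \emph{regular} one. We call its negation \emph{weak--strong
uniqueness}, and we prove it in two situations.
\begin{enumerate}
\item[(I)] \emph{There is $\varepsilon_d>0$, depending only on $d$, such that
every measurable, possibly anisotropic $\kappa$ with
$\|\kappa-I\|_\infty\leq\varepsilon_d$ and $\Lambda_\kappa=\Lambda_I$ is the
push-forward of $I$ by a bi-Lipschitz map fixing the boundary. If $\kappa$ is
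isotropic, then $\kappa=I$} (Theorem~\ref{thm:measurable}).
\item[(II)] \emph{If $\kappa_1,\kappa_2$ are isotropic, $\kappa_1$ is of class
$C^2$, $\kappa_2$ is H\"older continuous with any exponent, and
$\Lambda_{\kappa_1}=\Lambda_{\kappa_2}$, then $\kappa_1=\kappa_2$.} No
smallness is assumed, and a logarithmic modulus of continuity suffices
(Theorem~\ref{thm:continuous}).
\end{enumerate}
Statement (I) is the nonlinear counterpart, in the original class $L^\infty$,
of Calder\'on's theorem that the linearization at a constant conductivity is
injective. It is not a consequence of the inverse function theorem, because
the linearization does not have closed range.

For $d\geq3$, uniqueness among isotropic conductivities was proved in the
smooth case by Sylvester and Uhlmann \cite{SU}, in $C^1$ by Haberman and
Tataru \cite{HT}, in the Lipschitz class by Caro and Rogers \cite{CR}, and in
$W^{1,d}$ by Haberman \cite{Haberman} for $d=3,4$; see \cite{CJLT} for general
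$d$. The preprint \cite{Holder} reaches $C^{0,\alpha}$ for $d=3$ and $\alpha$
above a threshold of about $0.8146$. For anisotropic conductivities, Lin
\cite{Lin} proved rigidity near the Euclidean metric under smallness in a
H\"older norm, and Mu\~noz-Thon and Stefanov \cite{MS} proved rigidity near
conformally Euclidean metrics under smallness in a Sobolev norm. The preprint
\cite{OAIsmooth} establishes uniqueness for all smooth metrics. In each of
these results the regularity is required of both conductivities. To our
knowledge (I) is new even for isotropic $\kappa$, and (II) is new even for
constant $\kappa_1$. Perfect invisibility does occur if ellipticity is allowed
to degenerate, as Greenleaf, Lassas and Uhlmann \cite{GLU} showed.

At our level of regularity neither unique continuation nor the usual estimates
for complex geometrical optics solutions are available. We work instead with
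the Fredholm determinant attached to Faddeev's Green function \cite{Faddeev},
which is a function of the boundary data. Its logarithm, averaged over all
directions, has a negative second variation at the homogeneous medium, apart
from changes of variables. To exploit this one needs only an \emph{upper}
bound for the determinant, and upper bounds for determinants require no
control of an inverse operator.

Several ingredients are borrowed. The use of a determinant with a sign follows
the sum rules of spectral theory \cite{KS,LNS}, and has a planar relative in
the nonlinear Plancherel theorem \cite{NRT}. Averaging over the direction of
the complex frequency is an idea of Haberman and Tataru \cite{HT}. We separate
short and long distances as in renormalization theory \cite{Polchinski}, use a
corrector identity of the kind familiar from homogenization \cite{JKO}, and
run a stopping time argument in the manner of David and Semmes \cite{DS}.
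Harmonic coordinates also fix the gauge in \cite{Lin}. We emphasize that we do
not settle the case of merely measurable conductivities of large contrast.

Section~\ref{sec:prelim} introduces the determinant, and
Section~\ref{sec:ineq} proves the inequality for it. The two uniqueness
theorems are derived in Section~\ref{sec:unique} and translated into
statements on reflecting diffusions in Section~\ref{sec:prob}. A short summary
closes the paper.

\section{Preliminaries}\label{sec:prelim}
Throughout, $d\geq3$. Dot products are bilinear, $z^2=z\cdot z$,
$\me z=(1+|z|^2)^{1/2}$ and $e_z(x)=e^{z\cdot x}$ for $z\in\Cx^d$. A vector
$\zeta$ is \emph{null} if $\zeta^2=0$. We write
$\hat f(\mu)=\int e^{-i\mu\cdot x}f\dd x$ and $f^\lambda=f(\cdot/\lambda)$,
and we fix a smooth radial probability density $\rho$ supported in the unit
ball, with $\rho_t=t^{-d}\rho(\cdot/t)$. Lebesgue norms are denoted by
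$\|\cdot\|_r$, Schatten norms by $\|\cdot\|_{S_r}$ and operator norms by
$\|\cdot\|$. The symbol $\M$ stands for the mean over a unit vector $p$.
Constants $c,C>0$ depend only on $d$, except in Section~\ref{sec:continuous}.

\subsection{Conductivities and boundary measurements}
A \emph{conductivity} is a measurable field $\kappa$ of real symmetric
matrices which is bounded and uniformly positive definite. The symmetric
operator $\Lambda_\kappa$ is defined on $H^{1/2}(\partial D)$ by
\[
\me{\Lambda_\kappa\phi,\phi}=\min\Big\{\int_D\kappa\nabla u\cdot\nabla u\dd x:
u\in H^1(D),\ u|_{\partial D}=\phi\Big\}.
\]
For a map $F$ into $\R^d$, let $\nabla F$ be the matrix with columns
$\nabla F^j$. If $F$ is bi-Lipschitz and preserves orientation, then
\[
F_*\kappa=\frac{(\nabla F)^T\kappa\,\nabla F}{\det\nabla F}\circ F^{-1}
\]
is the conductivity for which $u\mapsto u\circ F^{-1}$ preserves the energy.

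\subsection{The determinant of a medium}
It is convenient to allow lower order terms. Put $\jet u=(u,\nabla u)$, with
transpose $\jet^t(f_0,f)=f_0-\nabla\cdot f$. A \emph{medium} is a bounded
measurable field $\bh$ of real symmetric $(1+d)\times(1+d)$ matrices,
vanishing outside a ball $B$, such that
\[
L=-\Delta+\jet^t\bh\,\jet
\]
is coercive on $\dot H^1(\R^d)$. A conductivity on $\R^d$ which equals $I$
outside $B$ is identified with the medium $\diag(0,\kappa-I)$.

For a convolution kernel $K$ let $[K]$ be the operator
$f\mapsto\jet(K*\jet^tf)$ on $L^2(B;\Cx^{1+d})$. For an operator $A$ acting on
such fields we use the matrix elements
\[
A\me{z,z'}=\int_B(A\,\jet e_{z'})\cdot\jet e_{-z}\dd x .
\]
Let $G_0$ be the Newtonian kernel. The operator $1+\bh[G_0]$ has the inverse
$1-\bh\,\jet L^{-1}\jet^t$, and we set $T=(1+\bh[G_0])^{-1}\bh$. If $u_0$ is
harmonic in $\R^d$, then $u=u_0-L^{-1}\jet^t\bh\,\jet u_0$ is the unique
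solution of $Lu=0$ with $u-u_0\in\dot H^1$, and $T\jet u_0=\bh\,\jet u$.

Two media are \emph{equivalent} if, for every $u_0$, their solutions $u$ agree
outside some ball. A medium equivalent to $0$ is \emph{invisible}. We use
three sources of equivalence.
\begin{enumerate}
\item[(E1)] Conductivities which agree outside $D$ and have the same
Dirichlet-to-Neumann map on $\partial D$ are equivalent. Indeed, one may
replace a solution inside $D$ by the solution for the other conductivity with
the same trace.
\item[(E2)] $\kappa$ and $\Phi_*\kappa$ are equivalent if $\Phi$ is
bi-Lipschitz and equals the identity outside a ball.
\item[(E3)] The substitution $u=e^{-\phi}v$ in the energy of a conductivity,
with $\phi$ Lipschitz and compactly supported, gives an equivalent medium.
Coercivity is preserved by Hardy's inequality.
\end{enumerate}
Equivalent conductivities remain equivalent under the dilation
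$\kappa\mapsto\kappa^\lambda$.

For a unit vector $p$, Faddeev's fundamental solution of $-\Delta$ is
\[
G_p(x)=-\frac1{(2\pi)^d}\int_{\R^d}\frac{e^{z\cdot x}}{z^2}\dd\xi,
\qquad z=p+i\xi .
\]
Integrating in the direction of $p$ by residues gives $G_p=G_0+H_p$, where
\begin{equation}\label{eqn:H}
H_p=-\frac1{(2\pi)^{d-1}}\int_{\xi\perp p,\ |\xi|<1}e_{|\xi|p+i\xi}\,
\frac{\mathrm d\xi}{2|\xi|}=:-\int e_\zeta\dd\mathfrak m_p(\zeta).
\end{equation}
Thus $\mathfrak m_p$ is a finite positive measure on a compact set of null
vectors, and $H_p$ is real and harmonic in $\R^d$. We define
\[
\Det(p)=\det(1+T[H_p]),\qquad T_p=(1+T[H_p])^{-1}T\quad\text{if }\Det(p)\neq0 .
\]

\begin{lemma}\label{lem:invariant}
Equivalent media have the same determinants $\Det(p)$ and, where
$\Det(p)\neq0$, the same values $T_p\me{\zeta,\zeta'}$ for null
$\zeta,\zeta'$. For an invisible medium, $\Det(p)=1$.
\end{lemma}
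\begin{proof}
Let $u$ be the solution belonging to $u_0=e_{\zeta'}$. Since
$\Delta u=\jet^t\bh\,\jet u$, we have
$T\me{\zeta,\zeta'}=\int u\,\Delta(\chi e_{-\zeta})\dd x$ for every
$\chi\in C_c^\infty$ equal to one on a large ball. This depends only on $u$
near infinity. By (\ref{eqn:H}), $[H_p]=-UU'$, where
$Ug=\int\jet e_\zeta\,g(\zeta)\dd\mathfrak m_p$ and
$U'f(\zeta)=\int_Bf\cdot\jet e_{-\zeta}\dd x$ are Hilbert--Schmidt. The kernel
of $U'TU$ is $T\me{\zeta,\zeta'}$. The assertions follow from
$\Det(p)=\det(1-U'TU)$ and $T_p=T+TU(1-U'TU)^{-1}U'T$.
\end{proof}

\subsection{Preliminaries on trace ideals}
We refer to \cite{Simon} for the standard facts. We shall often use that a
kernel of the form $(\alpha(\xi),\beta(\xi'))_{\mathcal H}$, with
$\alpha,\beta$ taking values in a Hilbert space $\mathcal H$, defines an
operator of trace norm at most $\|\alpha\|_2\|\beta\|_2$.

\begin{lemma}\label{lem:det}
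Let $X=A_1+A_2+A_3$ be a sum of trace class operators with $\|A_1\|\leq1/4$,
and put
\begin{align*}
\mathcal E&=\|A_1\|\,\|A_1\|_{S_2}^2+\|A_2\|_{S_2}^2+\|A_3\|_{S_1},\\
\varrho&=\log|\det(1+X)|-\re\big(\tr X-\tfrac12\tr(A_1+A_2)^2\big).
\end{align*}
Then $\varrho\leq C\mathcal E$. If $1+X$ is invertible, then also
$\varrho\geq-C\mathcal E\log(2+\|(1+X)^{-1}\|)$.
\end{lemma}
\begin{proof}
Split the singular values of $A_2$ at $1/4$, so that $A_2=A_2'+A_2''$ with
$\|A_2'\|\leq1/4$ and $\|A_2''\|_{S_1}\leq4\|A_2\|_{S_2}^2$. The operator
$A=A_1+A_2'$ satisfies $\|A\|\leq1/2$ and $\|A\|_{S_3}^3\leq C\mathcal E$. The
logarithmic series gives
\[
\log\det(1+A)=\tr A-\tfrac12\tr A^2+O(\mathcal E)
=\tr X-\tfrac12\tr(A_1+A_2)^2+O(\mathcal E).
\]
Now $1+X=(1+A)(1+Y)$ with $\|Y\|_{S_1}\leq C\mathcal E$, so the eigenvalues
$y_j$ of $Y$ satisfy $\sum|y_j|\leq C\mathcal E$. We always have
$\log|1+y_j|\leq|y_j|$. In the invertible case
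$|1+y_j|^{-1}\leq2\|(1+X)^{-1}\|$, and hence
$\log|1+y_j|\geq-C|y_j|\log(2+\|(1+X)^{-1}\|)$.
\end{proof}

\section{An inequality for the determinant}\label{sec:ineq}
In this section $\bh$ is a medium with $\|\bh\|_\infty\leq\eta$, where
$\eta>0$ is below a small dimensional constant. It is essential that no
constant depends on the size of $B$. The vector $p$ is either a unit vector or
zero, and $z=p+i\xi$, $z'=p+i\xi'$ with $\xi,\xi'\in\R^d$.

Let $G^\sharp$ be the kernel of $\int_0^2e^{t\Delta}\dd t$, and put
$Q=[G^\sharp]$ and $R_p=[G_p-G^\sharp]$. The operator $e_{-p}Qe_p$ is the
Fourier multiplier with symbol
\[
Q(z)=(1,z)\otimes(1,-z)\,\frac{e^{2z^2}-1}{z^2},
\]
which is bounded for $|\re z|\leq1$. Consequently
\[
V=(1+\bh Q)^{-1}\bh
\]
is a real symmetric operator with $\|e_{-p}Ve_p\|\leq2\eta$. Choose a
measurable square root $m(z)$ of $-e^{2z^2}/z^2$, and note that $|m|^2$ is
integrable in $\xi$. Then $R_p=J_pJ_p'$ with the Hilbert--Schmidt operators
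\[
J_pg=\frac1{(2\pi)^{d/2}}\int m(z)g(\xi)\,\jet e_z\dd\xi,\qquad
J_p'f(\xi)=\frac{m(z)}{(2\pi)^{d/2}}\int_Bf\cdot\jet e_{-z}\dd x .
\]
We write $X_p[A]=J_p'AJ_p$. This is the operator on $L^2(\R^d)$ with kernel
$(2\pi)^{-d}m(z)A\me{z,z'}m(z')$. We abbreviate $X_p=X_p[V]$. The
factorization $1+\bh[G_p]=(1+\bh Q)(1+VR_p)$ shows that
$1+T[H_p]=(1+VR_0)^{-1}(1+VR_p)$ and $T=(1+VR_0)^{-1}V$. Therefore
\begin{equation}\label{eqn:quot}
\Det(p)=\frac{\det(1+X_p)}{\det(1+X_0)},\qquad (1+X_0)^{-1}=1-J_0'TJ_0,
\end{equation}
and, if $\Det(p)\neq0$,
\begin{equation}\label{eqn:Tp}
T_p=V-VJ_p(1+X_p)^{-1}J_p'V .
\end{equation}

We shall approximate $V$ by a multiplication operator in the following sense.

\begin{definition}\label{def:linear}
Let $\bb=\diag(b_0,b)$, where $b_0$ is a real function and $b$ a real
$d\times d$ matrix field, both in $L^2(B)$. We call $\bb$ a \emph{linear part
of size $N$} if
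\begin{equation}\label{eqn:size}
\int\Big(|\hat b_0|^2|\mu|^{-2}+|\hat b|^2\min(|\mu|^{-1/4},|\mu|^{-1})\Big)
\dd\mu\leq N^2
\end{equation}
and if $E=V-\bb$ has the following properties for every $p$.
\begin{enumerate}
\item[(a)] $\|e_{-p}E(e_zv)\|_2\leq\eta N\me z|v|$ for all constant
$v\in\Cx^{1+d}$.
\item[(b)] $E\me{z,z'}=(\alpha(z),\beta(z'))_{\mathcal H}$ in some Hilbert
space, with $|\alpha(z)|,|\beta(z)|\leq N\me z^3$.
\end{enumerate}
\end{definition}

For $\mu\in\R^d\setminus\{0\}$ let $\mathcal A_\bb(\mu)$ be the mean of
\[
|\bb\me{\zeta,\bar\zeta}|^2=|\hat b_0(\mu)-\zeta\cdot\hat b(\mu)\bar\zeta|^2
\]
over the null vectors $\zeta=\frac12(\nu+i\mu)$, where $\nu\perp\mu$ is real
and $|\nu|=|\mu|$.

\begin{theorem}\label{thm:ineq}
Let $\bb$ be a linear part of size $N$, and put
$Z=(V-\bb R_0\bb)\me{0,0}$. Then
\begin{multline*}
\M\log|\Det(p)|\leq-c\int_{|\mu|<1/2}\frac{\mathcal A_\bb(\mu)}{|\mu|^2}\dd\mu\\
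+C|Z|+C\eta^{1/16}N^2\log\big(2+\|(1+X_0)^{-1}\|\big).
\end{multline*}
\end{theorem}

The proof needs two lemmata. The first one is the source of the sign.

\begin{lemma}\label{lem:sign}
We have
$\M\tr(\bb[H_p])^2\geq c\int_{|\mu|<1/2}\mathcal A_\bb(\mu)|\mu|^{-2}\dd\mu$.
\end{lemma}
\begin{proof}
Let $\mathcal F(\zeta,\zeta')$ be the mean of
$\bb\me{O\zeta,O\zeta'}\,\bb\me{O\zeta',O\zeta}$ over $O$ in the orthogonal
group. By (\ref{eqn:H}), for any fixed unit vector $p_0$,
\[
\M\tr(\bb[H_p])^2=\iint\mathcal F(\zeta,\zeta')
\dd\mathfrak m_{p_0}(\zeta)\dd\mathfrak m_{p_0}(\zeta').
\]
The function $\mathcal F$ is entire on $\Cx^d\times\Cx^d$. Each homogeneous
part of its Taylor series is an orthogonally invariant polynomial, and hence a
polynomial in $\zeta^2$, $\zeta\cdot\zeta'$ and $\zeta'^2$ by the first
fundamental theorem of invariant theory \cite{Weyl}. On pairs of null vectors,
$\mathcal F$ thus depends only on $\zeta\cdot\zeta'$.

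For $\zeta=|\xi|p_0+i\xi$ and $\zeta'=|\xi'|p_0+i\xi'$, with $\theta$ the
angle between $\xi$ and $\xi'$, we have
\[
\zeta\cdot\zeta'=k^2/2,\qquad k=2\sqrt{|\xi||\xi'|}\,\sin(\theta/2)\geq0 .
\]
The pair $\frac12(\nu+i\mu)$, $\frac12(\nu-i\mu)$ with $\nu\perp\mu$ and
$|\nu|=|\mu|=k$ has the same product. For this pair the two factors in the
definition of $\mathcal F$ are complex conjugates, because $\bb$ is real.
Hence $\mathcal F(\zeta,\zeta')$ is the mean of $\mathcal A_\bb$ over the
sphere $|\mu|=k$, and in particular it is nonnegative. Keep only
$|\xi|,|\xi'|\in[\frac12,1]$. The angle has density proportional to
$\sin^{d-3}\theta$, so $k$ has density at least $ck^{d-3}$ on
$(0,\frac12)$. This proves the claim.
\end{proof}

Put $w(\xi)=\me z^6|m(z)|^2$.

\begin{lemma}\label{lem:average}
Let $|p|=1$ and $|z^2|\leq1/2$. The mean of $w(\xi+\mu)$ over the sphere
$|\mu|=t$ is at most $Ce^{-t}/\max(t,|z^2|)$.
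\end{lemma}
\begin{proof}
For $t\geq3$ this follows from the Gaussian decay of $m$. For $t<3$ we must
average $|(z+i\mu)^2|^{-1}$, where
$(z+it\theta)^2=z^2-t^2+2it\,z\cdot\theta$ and $|\theta|=1$. If
$t\leq|z^2|/10$, this has modulus at least $|z^2|/2$. In general $p$ and $\xi$
are uniformly linearly independent, and the projection of $\theta$ to their
plane has density at most $C(1-|y|^2)^{-1/2}$ in the unit disk. So
$z\cdot\theta$ lies in a given complex disk of radius $r$ with probability at
most $Cr^{3/2}$. The mean is therefore at most $C/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
Let $\delta=\eta^{1/4}$ and $\mathcal U=\{\xi:|z^2|<\delta\}$. For $|p|=1$ the
map $\xi\mapsto z^2\in\Cx$ is a submersion near its zero set, so
$\int_{\mathcal U}|z^2|^{-r}\dd\xi\leq C_r\delta^{2-r}$ for $r<2$. Together
with a direct computation for $p=0$, this gives
\begin{equation}\label{eqn:U}
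\int_{\mathcal U}w\dd\xi\leq C\delta^{1/2},\qquad\int w\dd\xi\leq C .
\end{equation}
For an integral operator $A$ let $A^\far$ be obtained by restricting its
kernel to $\xi,\xi'\notin\mathcal U$, and let $A^\near=A-A^\far$. Outside
$\mathcal U$ we have $w\leq C\delta^{-1}e^{-|\xi|^2}$. Plancherel's theorem,
the bound on $V$, (\ref{eqn:size}) and (a) yield
\begin{gather*}
\|X_p^\far\|\leq C\eta\delta^{-1},\qquad
\|X_p[\bb]^\far\|_{S_2}\leq C\delta^{-1}N,\\
\|X_p[E]^\far\|_{S_2}\leq C\eta\delta^{-1/2}N .
\end{gather*}
By (b) and (\ref{eqn:U}), $\|X_p[E]^\near\|_{S_1}\leq C\delta^{1/4}N^2$.

It remains to estimate $X_p[\bb]^\near$. Recall that
$\bb\me{z,z'}=\hat b_0(\xi-\xi')-z\cdot\hat b(\xi-\xi')z'$. By rotation
invariance, the mean over $p$ of $\int_{\mathcal U}w(\xi)w(\xi+\mu)\dd\xi$
equals its mean over the direction of $\mu$. By Lemma~\ref{lem:average} it is
at most
\[
Ce^{-|\mu|}|\mu|^{-1/4}\int_{\mathcal U}|z^2|^{-7/4}\dd\xi
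\leq C\delta^{1/4}e^{-|\mu|}|\mu|^{-1/4}.
\]
Hence $\M\|X_p[\bb]^\near\|_{S_2}^2\leq C\delta^{1/4}N^2$. The same bound
holds for $p=0$. Indeed, in the term containing $b$ the factors $z,z'$ cancel
the singularities of $m$, and for the term containing $b_0$ we use
\[
\int_{\mathcal U}\frac{\mathrm d\xi}{|\xi|^2|\xi+\mu|^2}
\leq\frac2{|\mu|^2}\int_{\mathcal U}\big(|\xi|^{-2}+|\xi+\mu|^{-2}\big)\dd\xi
\leq\frac{C\delta^{1/2}}{|\mu|^2}.
\]

Apply Lemma~\ref{lem:det} with $A_1=X_p^\far$, $A_2=X_p[\bb]^\near$ and
$A_3=X_p[E]^\near$. The quantity $\mathcal E$ is at most
$C(\eta\delta^{-3}+\delta^{1/4})N^2\leq C\eta^{1/16}N^2$, both for $p=0$ and
in the mean over unit vectors. Moreover $A_1+A_2=X_p[\bb]+X_p[E]^\far$, so
that
\[
\tr(A_1+A_2)^2=\tr(\bb R_p)^2+O(\eta\delta^{-3/2}N^2),\qquad
\tr X_p=\tr VR_p .
\]
We use the upper bound of Lemma~\ref{lem:det} for the numerator in
(\ref{eqn:quot}) and the lower bound for the denominator. Since
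$R_p=R_0+[H_p]$, we find that $\M\log|\Det(p)|$ is bounded by the last term in
the theorem plus
\[
\M\tr\big((V-\bb R_0\bb)[H_p]\big)-\tfrac12\M\tr(\bb[H_p])^2 .
\]
The function $\M H_p$ is harmonic and radial in $\R^d$, hence constant. The
first term is therefore a constant multiple of $Z$, and Lemma~\ref{lem:sign}
estimates the second.
\end{proof}

\section{Weak--strong uniqueness}\label{sec:unique}

\subsection{Measurable anisotropic conductivities}
Our result for conductivities without any regularity reads as follows.

\begin{theorem}\label{thm:measurable}
For every $d\geq3$ there is $\varepsilon_d>0$ with the following property. Let
$D\subset\R^d$ be a bounded Lipschitz domain and $\kappa$ a measurable,
possibly anisotropic conductivity on $D$ such that
\[
\|\kappa-I\|_\infty\leq\varepsilon_d,\qquad\Lambda_\kappa=\Lambda_I .
\]
Let $F^j$ solve (\ref{eqn:con}) with boundary values $x_j$. Then
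$F=(F^1,\dots,F^d)$ is a bi-Lipschitz homeomorphism of $\overline D$ fixing
$\partial D$ pointwise, and $F_*\kappa=I$. If $\kappa$ is isotropic, then
$\kappa=I$ almost everywhere.
\end{theorem}

For a conductivity $\kappa=I+h$ on $\R^d$ with $h$ compactly supported, let
$F^j$ be the solution with $F^j-x_j\in\dot H^1$. We call $F$ the
\emph{harmonic coordinates} and $b=h\nabla F$ the \emph{polarization}. If $S$
is the multiplier with symbol $S(\mu)=\mu\otimes\mu/|\mu|^2$, acting on
columns, then
\begin{equation}\label{eqn:F}
\nabla F=I-Sb .
\end{equation}
Put $\|b\|_*^2=\int|\hat b|^2|\mu|^{-1/2}\dd\mu$, which is finite because
$b\in L^1\cap L^2$. We first show that the polarization of an invisible
conductivity is controlled by the deviation of $F$ from the identity.

\begin{lemma}\label{lem:polar}
There is $\eta_1>0$, depending only on $d$, such that every invisible
conductivity with $\|\kappa-I\|_\infty\leq\eta_1$ satisfies
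$\|b\|_*\leq C\|\nabla F-I\|_*$.
\end{lemma}
\begin{proof}
Let $\eta=\eta_1$. Only the gradient components of $\jet u$ occur, so we
regard $Q$ and $V$ as acting on $\Cx^d$-valued fields. Then
$Q(z)=(1-e^{2z^2})\,z\otimes z/z^2$. We claim that $\bb=\diag(0,b)$ is a
linear part of size $N$, where
\[
N^2=C\int|\hat b|^2\min(|\mu|^{-1/4},|\mu|^{-1})\dd\mu .
\]
For a smooth vector field $g$ we have $h((\nabla F)g+Q(bg))=(1+hQ)(bg)$, that
is, $V((\nabla F)g+Q(bg))=bg$. By (\ref{eqn:F}) this is the corrector identity
\[
Vg=bg+V\big((Sb)g-Q(bg)\big).
\]
For $g=e_zv$ it becomes
\begin{equation}\label{eqn:corr}
E(e_zv)=V(e_z\psi_zv),\qquad
\hat\psi_z(\mu)=\big(S(\mu)-Q(z+i\mu)\big)\hat b(\mu).
\end{equation}
For $|\re z|\leq1$ we have $|S(\mu)-Q(z+i\mu)|\leq C\me z/\me\mu$. This
follows from boundedness when $|\mu|\leq C\me z$, and from the formula for $Q$
otherwise. Thus
$\|\psi_z\|_{H^{1/2}}\leq C\me z\|b\|_{H^{-1/2}}$, which gives (a). Using the
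symmetry of $V$ and (\ref{eqn:corr}) a second time, we obtain
\[
E\me{z,z'}=-\int e_{i\xi'}\psi_{z'}z'\cdot e_{-i\xi}\,bz\dd x
-\int(e_{-p}Ve_p)(e_{i\xi'}\psi_{z'}z')\cdot e_{-i\xi}\psi_{-z}z\dd x .
\]
The first integral is a pairing of $H^{1/2}$ with $H^{-1/2}$, and the second
is a pairing in $L^2$. Multiplication by $e_{i\xi}$ has norm at most
$C\me\xi^{1/2}$ on $H^{\pm1/2}$, so (b) follows. This proves the claim.

In the present case $Z=0$, $\|X_0\|\leq C\eta$ and $\Det(p)=1$.
Theorem~\ref{thm:ineq} therefore gives
\begin{equation}\label{eqn:onshell}
\int_{|\mu|<1/2}\mathcal A_\bb(\mu)|\mu|^{-2}\dd\mu\leq C\eta^{1/16}N^2 .
\end{equation}
The symmetry of $V$ also implies, for constant vectors $v,v'$, that
\[
v\cdot(\hat b-\hat b^T)(\xi-\xi')v'
=\int E(e_{-i\xi}v)\cdot e_{i\xi'}v'\dd x
-\int E(e_{i\xi'}v')\cdot e_{-i\xi}v\dd x .
\]
We square this and integrate over $|\xi|,|\xi'|\leq1$. By (a) and Plancherel's
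theorem,
\begin{equation}\label{eqn:skew}
\int_{|\mu|<1/2}|\hat b-\hat b^T|^2\dd\mu\leq C\eta^2N^2 .
\end{equation}
If a complex matrix $M$ satisfies $M=M^T$ and $S(\mu)M=0$, then
$\zeta\cdot M\bar\zeta=\frac14\nu\cdot M\nu$. This vanishes for all admissible
$\nu$ only if $M=0$. By equivalence of norms in finite dimension,
\[
|\hat b|^2\leq C\big(|\mu|^{-4}\mathcal A_\bb+|\hat b-\hat b^T|^2
+|S\hat b|^2\big).
\]
With (\ref{eqn:onshell}) and (\ref{eqn:skew}) we conclude that
\begin{equation}\label{eqn:onescale}
\int_{|\mu|<1/2}|\mu|^2|\hat b|^2\dd\mu
\leq C\eta^{1/16}N^2+C\int_{|\mu|<1/2}|S\hat b|^2\dd\mu .
\end{equation}

Each dilation $\kappa^\lambda$ is invisible and has polarization $b^\lambda$.
For a function $k\geq0$,
\[
\int_0^\infty\!\!\int|\widehat{b^\lambda}|^2k(|\mu|)\dd\mu\,
\frac{\mathrm d\lambda}{\lambda^{d+3/2}}
=\|b\|_*^2\int_0^\infty k(t)t^{-1/2}\dd t .
\]
The last integral is finite and positive for each of the three weights in
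(\ref{eqn:onescale}). Hence
$\|b\|_*^2\leq C\eta^{1/16}\|b\|_*^2+C\|Sb\|_*^2$, and the first term on the
right is absorbed if $\eta_1$ is small.
\end{proof}

If $F$ were known to be close to an isometry, we could apply the lemma to
$F_*\kappa$, whose harmonic coordinates are the identity. A priori, however,
$F$ need be neither Lipschitz nor injective. We therefore smooth $F$ at the
first scale at which it stops looking like a rigid motion, and then show that
there is no such scale.

\begin{proof}[Proof of Theorem \ref{thm:measurable}]
Extend $\kappa$ by $I$ and $F$ by the identity. By (E1), $\kappa$ is invisible
and $F$ gives its harmonic coordinates. The map $F$ is continuous by the
theorem of De Giorgi and Nash. We first fix a small dimensional constant
$\eta$, and then $\varepsilon=\varepsilon_d$ much smaller than $\eta$.

\emph{Step 1: The stopping scale.} Put $A_t=\nabla F*\rho_t$ and
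\[
\mathcal S=\{(y,t)\in\R^d\times(0,\infty):\dist(A_t(y),SO(d))\geq\eta\}.
\]
This set is relatively closed, and it is bounded because $\nabla F-I$ is
integrable and compactly supported. Let $s(x)$ be the supremum of $0$ and the
numbers $t-|x-y|$, $(y,t)\in\mathcal S$. The function $s$ is $1$-Lipschitz and
has compact support. We claim that for $t>0$ with $t\geq s(x)$,
\begin{equation}\label{eqn:osc}
\dist(A_t(x),SO(d))\leq\eta,\qquad
t^{-d}\int_{B(x,t)}|\nabla F-A_t(x)|^2\leq C\varepsilon^2 .
\end{equation}
The first inequality follows from the definition of $s$ and continuity. For
the second, let $\Theta^2$ be the supremum of
$r^{-d}\int_{B(x,r)}|\nabla F|^2$ over $r\geq t$, which is finite. In
(\ref{eqn:F}), split $b=h\nabla F$ into its parts inside and outside
$B(x,2r)$. The $L^2$ boundedness of $S$ and the smoothness of its kernel give
\[
r^{-d}\int_{B(x,r)}|\nabla F-A_r(x)|^2\leq C\varepsilon^2\Theta^2,\qquad
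r\geq t .
\]
As $|A_r(x)|\leq C$, we get $\Theta\leq C+C\varepsilon\Theta$. Hence
$\Theta\leq C$, and (\ref{eqn:osc}) follows. Comparing overlapping balls, we
also see that $A_{t'}(x')=A_t(x)+O(\varepsilon)$ whenever $t\geq s(x)$,
$|x'-x|\leq t$ and $t/4\leq t'\leq4t$.

\emph{Step 2: The change of variables.} Define
\[
\Phi(x)=\int F(x-s(x)y)\rho(y)\dd y,
\]
and define $\Phi_n$ in the same way with $s_n=s+1/n$. Since $\rho$ has zero
first moments, (\ref{eqn:osc}) gives
$|\partial_t(F*\rho_t)(x)|\leq C\varepsilon$ for $t\geq s(x)$. Therefore
$\nabla\Phi_n=A_{s_n}+O(\varepsilon)$ almost everywhere. Near each point,
$\nabla\Phi_n$ is thus within $2\eta$ of a fixed rotation. So $\Phi_n$ is a
local homeomorphism, and it is the identity outside a ball. It is then a
covering of $\R^d$ and hence a homeomorphism, and both $\Phi_n$ and its
inverse have Lipschitz constant at most $1+C\eta$. The same is true of the
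limit $\Phi$. Moreover
\begin{equation}\label{eqn:Phi}
\Phi=F\text{ on }\{s=0\},\qquad
\nabla\Phi=A_s+O(\varepsilon)\text{ a.e.\ on }\{s>0\}.
\end{equation}
The conductivity $\tilde\kappa=\Phi_*\kappa$ is invisible by (E2), and
$\|\tilde\kappa-I\|_\infty\leq C\eta\leq\eta_1$. Its harmonic coordinates are
$\tilde F=F\circ\Phi^{-1}$. Let $\tilde b$ be its polarization. The norm
$\|\nabla\tilde F-I\|_*$ is the $\dot H^{3/4}$ norm of
$(F-\Phi)\circ\Phi^{-1}$. By its expression as a double integral of
differences, this norm changes only by a bounded factor under $\Phi$.
Lemma~\ref{lem:polar} yields
\begin{equation}\label{eqn:key}
\|\tilde b\|_*^2\leq C\int|\mu|^{3/2}\,|\widehat{F-\Phi}|^2\dd\mu .
\end{equation}

\emph{Step 3: An upper bound.} If $t=s(x)>0$, then (\ref{eqn:osc}),
(\ref{eqn:Phi}) and Poincar\'e's inequality give
\[
\int_{B(x,t/2)}\big(t^{-2}|F-\Phi|^2+|\nabla(F-\Phi)|^2\big)
\leq C\varepsilon^2t^d .
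\]
Let $(\chi_k)_{k\in\mathbb Z}$ be a smooth dyadic partition of unity on
$(0,\infty)$ with $\chi_k$ supported in $[2^{k-1},2^{k+1}]$. Then
$F-\Phi=\sum_k\varphi_k$, where $\varphi_k=\chi_k(s)(F-\Phi)$. Covering the
support of $\varphi_k$ by such balls with bounded overlap, we obtain
\[
4^{-k}\|\varphi_k\|_2^2+\|\nabla\varphi_k\|_2^2
\leq C\varepsilon^2\,|\{s\geq2^{k-2}\}| .
\]
We have $\sum_k2^{-k/2}(4^{-k}+|\mu|^2)^{-1}\leq C|\mu|^{-3/2}$. Hence
(\ref{eqn:key}) and the Cauchy--Schwarz inequality imply
\begin{equation}\label{eqn:upper}
\|\tilde b\|_*^2
\leq C\sum_k2^{k/2}\int(4^{-k}+|\mu|^2)|\hat\varphi_k|^2\dd\mu
\leq C\varepsilon^2\int s^{1/2}\dd x .
\end{equation}

\emph{Step 4: A lower bound.} If $s(x)>0$, the supremum defining $s(x)$ is
attained at some $(y,t)\in\mathcal S$. Then $s(y)=t$, $|x-y|<t$ and
$s(x)\leq t$. Let $P_k$ be a maximal $2^k$-separated set of points $y$ with
$(y,s(y))\in\mathcal S$ and $2^k\leq s(y)<2^{k+1}$. It follows that
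\begin{equation}\label{eqn:cover}
\int s^{1/2}\dd x\leq C\sum_k2^{k(d+1/2)}\,\#P_k .
\end{equation}
Take $y\in P_k$ and $A=A_{s(y)}(y)$, so that $\dist(A,SO(d))=\eta$. If
$1+\sigma_i$ are the singular values of $A$, the matrix $M=A^TA/\det A-I$ has
the eigenvalues $2\sigma_i-\sum_j\sigma_j+O(\eta^2)$. The linear map occurring
here is invertible because $d\neq2$, and so $|M|\geq c\eta$.

On $B(y,2^{k-1})$ we have $\nabla\Phi=A+O(\varepsilon)$ almost everywhere and
$\nabla F=A+O(\varepsilon)$ in quadratic mean. On the ball
$B(\Phi(y),2^{k-2})$ it follows that $\tilde\kappa-I=M+O(\varepsilon)$, and
that $\nabla\tilde F=I+O(\varepsilon)$ and $\tilde b=M+O(\varepsilon)$ in
quadratic mean. Thus $|\tilde b*\rho_t|\geq c\eta$ on $B(\Phi(y),2^{k-3})$ for
$2^{k-4}<t<2^{k-3}$. These regions of $\R^d\times(0,\infty)$ are pairwise
disjoint as $k$ and $y\in P_k$ vary. By Plancherel's theorem and
(\ref{eqn:cover}),
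\begin{equation}\label{eqn:lower}
\|\tilde b\|_*^2=c\int_0^\infty\!\!\int|\tilde b*\rho_t|^2\dd x\,
\frac{\mathrm dt}{t^{1/2}}\geq c\eta^2\int s^{1/2}\dd x .
\end{equation}

\emph{Step 5: Conclusion.} If $\varepsilon/\eta$ is small enough, then
(\ref{eqn:upper}) and (\ref{eqn:lower}) force $s\equiv0$ and $\tilde b=0$.
Hence $F=\Phi$ is bi-Lipschitz, $\tilde F$ is the identity, and
$F_*\kappa-I=\tilde b=0$. Since $F$ fixes every point outside $D$, it maps
$\overline D$ onto itself.

If $\kappa$ is isotropic, then $\nabla F$ is almost everywhere a positive
multiple of a rotation. Thus $\tr\nabla F\leq d(\det\nabla F)^{1/d}$, with
equality only for multiples of $I$. The means of $\tr\nabla F$ and
$\det\nabla F$ over $D$ are $d$ and $1$. The equality case of Jensen's
inequality gives $\nabla F=I$, and so $\kappa=I$.
\end{proof}

\begin{remark}
By a linear change of variables, $I$ may be replaced by any constant
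conductivity $\kappa_0$. The smallness condition becomes
$\|\kappa_0^{-1/2}\kappa\,\kappa_0^{-1/2}-I\|_\infty\leq\varepsilon_d$.
\end{remark}

\subsection{Continuous isotropic conductivities}\label{sec:continuous}
For isotropic conductivities, a very weak modulus of continuity allows us to
drop the smallness assumption and to treat a general regular background.

\begin{theorem}\label{thm:continuous}
Let $D\subset\R^d$, $d\geq3$, be a bounded Lipschitz domain, and let
$\kappa_1,\kappa_2$ be positive functions on $\overline D$. Assume that
$\kappa_1$ is the restriction of a $C^2$ function and that
\begin{equation}\label{eqn:modulus}
|\kappa_2(x)-\kappa_2(y)|\leq C\,\big|\log|x-y|\big|^{-40},\qquad
0<|x-y|\leq1/2 .
\end{equation}
If $\Lambda_{\kappa_1}=\Lambda_{\kappa_2}$, then $\kappa_1=\kappa_2$. In
particular this holds for $\kappa_2\in C^{0,\alpha}(\overline D)$ with any
$\alpha>0$.
\end{theorem}

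We have not tried to optimize the exponent in (\ref{eqn:modulus}). In this
subsection constants may depend on $D$, $\kappa_1$ and $\kappa_2$, but not on
the large dilation parameter $\lambda$. We put $n=\lambda^{d-2}$.

On a Lipschitz domain, the Dirichlet-to-Neumann map determines the boundary
values of a continuous isotropic conductivity \cite{Brown}. We extend
$\kappa_1$ to a positive $C^2$ function equal to one outside a ball, and we
set $\kappa_2=\kappa_1$ outside $D$. Then (\ref{eqn:modulus}) holds on $\R^d$.
By (E1), $\kappa_1^\lambda$ and $\kappa_2^\lambda$ are equivalent. We denote
their common determinant by $\Det_\lambda$, take $B$ of radius $C\lambda$, and
write $\kappa_j=e^{2f_j}$.

We shall repeatedly use the identity
\begin{equation}\label{eqn:Born}
V=\bh-\bh\,Q(1+\bh Q)^{-1}\bh .
\end{equation}
The matrix elements of the last term have the form
$(\alpha(z),\beta(z'))_{L^2}$ with
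$|\alpha(z)|,|\beta(z)|\leq C\me z\|\bh\|_2$. Those of a multiplication
operator $\mathbf g$ have this form with the bound
$C\me z\|\mathbf g\|_1^{1/2}$.

\begin{lemma}\label{lem:smooth}
For large $\lambda$ and all unit vectors $p$ we have
$\log|\Det_\lambda(p)|\geq-Cn$.
\end{lemma}
\begin{proof}
Use (E3) with $\phi=f_1^\lambda$. The resulting medium is $\diag(q,0)$, where
$q=\Delta f_1^\lambda+|\nabla f_1^\lambda|^2$ satisfies
$\|q\|_\infty\leq C\lambda^{-2}$ and $\|q\|_1\leq Cn$. By (\ref{eqn:Born}),
the operators $X_p$ and $X_0$ have trace norm at most $Cn$. The estimate of
Sylvester and Uhlmann \cite{SU} states, after scaling, that convolution with
$e_{-p}G_p$ has norm at most $CR$ on $L^2$ of a ball of radius $R\geq1$. The
nonzero eigenvalues of $X_p$ are those of $e_{-p}VR_pe_p$, and so they have
modulus at most $C\lambda^{-2}\cdot\lambda\leq1/2$. Hence
$\log|\det(1+X_p)|\geq-Cn$. Since $\log|\det(1+X_0)|\leq Cn$, the claim
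follows from (\ref{eqn:quot}).
\end{proof}

For a rough conductivity $e^{2f}$ we can remove only the low frequencies. Let
$f$ be $f_1$ or $f_2$, and put
\[
\phi=f^\lambda*\rho,\qquad a=\nabla\phi,\qquad g=f^\lambda-\phi .
\]
The substitution (E3) turns the energy into $\int e^{2g}|\nabla v-av|^2\dd x$.
After an integration by parts this is the energy of the medium
\begin{equation}\label{eqn:h}
\bh=\begin{pmatrix}\Delta\phi+e^{2g}|a|^2&(1-e^{2g})a^T\\
(1-e^{2g})a&(e^{2g}-1)I\end{pmatrix}.
\end{equation}
By (\ref{eqn:modulus}), the fields $a$, $g$, $\Delta\phi$ and $\bh$ are
bounded by $\eta=C(\log\lambda)^{-40}$. Put $\bb=\diag(\Delta\phi,2gI)$. Since
$1-\hat\rho(\mu)=O(|\mu|^2)$,
\begin{equation}\label{eqn:bhat}
|\hat\bb(\mu)|\leq C\min(1,|\mu|^2)\,|\widehat{f^\lambda}(\mu)| .
\end{equation}
If $\zeta,\zeta'$ are null and $\zeta-\zeta'=i\mu$ with $\mu$ real, then
$\zeta\cdot\zeta'=|\mu|^2/2$, and therefore
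\begin{equation}\label{eqn:bshell}
\bb\me{\zeta,\zeta'}=-|\mu|^2\,\widehat{f^\lambda}(\mu).
\end{equation}

The decisive point is that the boundary data force $\kappa_2$ to have a
derivative.

\begin{lemma}\label{lem:H1}
We have $f_2\in H^1(\R^d)$.
\end{lemma}
\begin{proof}
Let $f=f_2$ and
\[
\omega(\lambda)=\int\min(1,|\mu|^2/\lambda^2)\,|\hat f|^2\dd\mu,\qquad
N^2=C\lambda^d\omega(\lambda).
\]
The function $\psi=|a|+|g|+|\Delta\phi|$ satisfies
$\|\psi\|_2^2\leq C\lambda^d\omega(\lambda)$. We also have $|\bh|\leq C\psi$
and $|\bh-\bb|\leq C\psi^2$. By (\ref{eqn:Born}) and (\ref{eqn:bhat}), $\bb$
is a linear part of size $N$. Since $\int\Delta\phi=0$, the same formulae give
\begin{align*}
Z&=\int|a|^2-\int\Delta\phi\,(G^\sharp*\Delta\phi)
-\int\Delta\phi\,\big((G_0-G^\sharp)*\Delta\phi\big)+O(\eta N^2)\\
&=O(\eta N^2),
\end{align*}
because $G_0*\Delta\phi=-\phi$.

By Hardy's inequality, $\|\jet v\|_{L^2(B)}\leq C\lambda\|\nabla v\|_2$ and
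$\|\nabla v\|_2\leq C\lambda\|\nabla(e^{-\phi}v)\|_2$. The coercivity constant
of $\bh$ is thus at least $c\lambda^{-2}$, and $\|T\|\leq C\lambda^4$. The
operators $J_0$ and $J_0'$ have norm at most $C\lambda^{d/2}$, so
(\ref{eqn:quot}) gives $\|(1+X_0)^{-1}\|\leq C\lambda^{d+4}$.
Theorem~\ref{thm:ineq}, Lemma~\ref{lem:smooth} and (\ref{eqn:bshell}) now
yield
\[
n\int_{|\mu|<\lambda/2}|\mu|^2|\hat f|^2\dd\mu
\leq Cn+C(\log\lambda)^{-3/2}\lambda^d\omega(\lambda).
\]
The function $\omega$ decreases to zero, and
$-\lambda\omega'(\lambda)=2\lambda^{-2}\int_{|\mu|<\lambda}|\mu|^2|\hat f|^2$.
Replacing $\lambda$ by $2\lambda$ above, we obtain for large $\lambda$
\[
-\lambda\omega'(\lambda)\leq C\lambda^{-2}
+C(\log\lambda)^{-3/2}\omega(\lambda).
\]
Divide by $\lambda$ and integrate to infinity, using the monotonicity of
$\omega$. The result is
$\omega(\lambda)\leq C\lambda^{-2}+C(\log\lambda)^{-1/2}\omega(\lambda)$. So
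$\lambda^2\omega(\lambda)$ is bounded, and monotone convergence shows that
$\int|\mu|^2|\hat f|^2<\infty$.
\end{proof}

We still have no bound for $(1+X_p)^{-1}$. In the last step we get around this
by discarding a subspace of small dimension.

\begin{proof}[Proof of Theorem \ref{thm:continuous}]
Fix a unit vector $p$ and a cap $\Sigma$ of diameter one in the sphere
$\{\xi\perp p:|\xi|=1\}$, so that $p+i\xi$ is null for $\xi\in\Sigma$. In this
proof $\M$ denotes the mean over all rotations of the pair $(p,\Sigma)$.
Define $K$ and $K'$ like $J_p$ and $J_p'$, with $L^2(\Sigma)$ in place of
$L^2(\R^d)$ and without the factor $(2\pi)^{-d/2}m$. Then $K'AK$ has the
kernel $A\me{p+i\xi,p+i\xi'}$ on $\Sigma\times\Sigma$.

Consider the medium (\ref{eqn:h}) for $f=f_1$ and for $f=f_2$. By
Lemma~\ref{lem:smooth}, $\Det_\lambda(p)\neq0$. By Lemma~\ref{lem:invariant}
and (\ref{eqn:Tp}), the operator
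\begin{equation}\label{eqn:same}
K'T_pK=K'VK-(K'VJ_p)(1+X_p)^{-1}(J_p'VK)
\end{equation}
is the same for both media.

\emph{Step 1: A decomposition of $V$.} Given $\varepsilon>0$, choose
$W\in C_c^\infty$ with $\|W-|\nabla f|^2\|_1\leq\varepsilon$, and put
$\bb'=\bb+\diag(\lambda^{-2}W^\lambda,0)$. Since $f\in H^1$, dominated
convergence gives
\[
\|a\|_2^2=O(n),\qquad
\|g\|_2^2+\|\Delta\phi\|_2^2+\|a-\nabla f^\lambda\|_2^2=o(n)
\]
as $\lambda\to\infty$. Hence $\|\bh\|_2^2=o(n)$ and
$\|\bh-\bb'\|_1\leq(\varepsilon+o(1))n$. By (\ref{eqn:Born}), if $V-\bb'$ is
multiplied by $J_p'$ or $K'$ on the left and by $J_p$ or $K$ on the right, the
product has trace norm at most $(C\varepsilon+o(1))n$.

By Lemma~\ref{lem:average}, the means of $\int w(\xi)w(\xi+\mu)\dd\xi$ and of
$\int_\Sigma w(\xi+\mu)\dd\xi$ are at most $C/|\mu|$. (In the first integral,
the region $|z^2|>1/2$ contributes at most $Ce^{-|\mu|}$.) Consequently each
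of the operators $J_p'\bb'J_p$, $J_p'\bb'K$ and $K'\bb'J_p$ has mean squared
Hilbert--Schmidt norm at most
\[
C\int\frac{|\hat\bb'|^2}{|\mu|}\dd\mu
\leq Cn\int\min\Big(\frac{|\mu|}\lambda,\frac\lambda{|\mu|}\Big)
|\mu|^2|\hat f|^2\dd\mu+C_W\lambda^{d-3}=o(n).
\]

\emph{Step 2: The last term in (\ref{eqn:same}) is negligible.} For this step
only, let $\varepsilon$ tend to zero slowly as $\lambda\to\infty$. Then each
of $X_p$, $J_p'VK$ and $K'VJ_p$ is a sum $A_1+A_2$ with
$\M(\|A_1\|_{S_2}^2+\|A_2\|_{S_1})=o(n)$. Remove from $A_1$ and $A_2$ the
singular values larger than $1/4$. This is a modification of mean rank $o(n)$.
The modified operators have norm at most $1/2$ and mean squared
Hilbert--Schmidt norm $o(n)$. The product in (\ref{eqn:same}), formed with the
modified operators, therefore has mean trace norm $o(n)$. By the resolvent
identity it differs from the original product by an operator of mean rank
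$o(n)$.

\emph{Step 3: Comparison of the two media.} Fix $\varepsilon$ again, and put
$A=K'(\bb_1'-\bb_2')K$. By (\ref{eqn:same}) and the first two steps,
$A=Y+Y'$, where $\M\|Y\|_{S_1}\leq(C\varepsilon+o(1))n$ and
$\M\rank Y'=o(n)$. Projecting onto the range of $Y'$ and onto its orthogonal
complement, we see that
\begin{equation}\label{eqn:rank}
\|A\|_{S_1}\leq\|Y\|_{S_1}+(\rank Y')^{1/2}\|A\|_{S_2}.
\end{equation}
By (\ref{eqn:bshell}), $A$ has the kernel $n\hat r(\lambda(\xi-\xi'))$, where
$r=\Delta(f_1-f_2)+W_1-W_2$. The cap $\Sigma$ has dimension $d-2$. After
averaging over rotations, the image of the measure on $\Sigma\times\Sigma$
under $(\xi,\xi')\mapsto\xi-\xi'$ is thus
$\varpi(|\mu|)|\mu|^{-2}\dd\mu$, with $\varpi$ bounded and $\varpi(0+)>0$. In
particular
\[
\M\|A\|_{S_2}^2\leq Cn\int|\hat r|^2|\mu|^{-2}\dd\mu,
\]
and the integral is finite by Lemma~\ref{lem:H1}. Now (\ref{eqn:rank}) gives
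$\M\|A\|_{S_1}\leq(C\varepsilon+o(1))n$.

For $\chi\in C_c^\infty(\R^d)$ let $A_\chi$ have the kernel
$n\chi(\lambda(\xi'-\xi))$ on $\Sigma\times\Sigma$. By Schur's test
$\|A_\chi\|\leq C_\chi$, and
\[
n^{-1}\M\tr AA_\chi=\int\hat r(\mu)\chi(\mu)\,\varpi(|\mu|/\lambda)\,
|\mu|^{-2}\dd\mu .
\]
Letting $\lambda\to\infty$, we obtain
$|\int\hat r\chi|\mu|^{-2}\dd\mu|\leq C_\chi\varepsilon$. As
$\varepsilon\to0$, the functions $\widehat{W_j}$ converge uniformly to the
Fourier transforms of $|\nabla f_j|^2$. Since $\chi$ was arbitrary,
\[
\Delta(f_1-f_2)+|\nabla f_1|^2-|\nabla f_2|^2=0\quad\text{in }\R^d .
\]
We test this equation with $(f_1-f_2)e^{f_1+f_2}$, which is continuous,
compactly supported and in $H^1$. This gives
$\int e^{f_1+f_2}|\nabla(f_1-f_2)|^2\dd x=0$, and hence $f_1=f_2$.
\end{proof}

\section{The probabilistic inverse problem}\label{sec:prob}
Let $\X^\kappa$ be the reflecting diffusion on $\overline D$ associated with
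the Dirichlet form $\int_D\kappa\nabla u\cdot\nabla v\dd x$ with domain
$H^1(D)$ in $L^2(D)$. Thus $\X^I$ is reflecting Brownian motion with generator
$\Delta$. As in \cite{PS1}, the \emph{boundary process} $\vX^\kappa$ is
obtained by running $\X^\kappa$ with the inverse of its boundary local time,
whose Revuz measure is the surface measure. Let $\tau_D$ be the first exit
time from $D$.

\begin{theorem}\label{thm:prob}
Let $D\subset\R^d$, $d\geq3$, be a bounded Lipschitz domain.
\begin{enumerate}
\item[(i)] Let $\kappa$ be a measurable conductivity with
$\|\kappa-I\|_\infty\leq\varepsilon_d$, and suppose that $\vX^\kappa$ and
$\vX^I$ have the same law. Then the mean exit position
\[
F(x)=\mathbb E_x\X^\kappa_{\tau_D}
\]
is a bi-Lipschitz homeomorphism of $\overline D$ fixing $\partial D$. The
process $F(\X^\kappa)$, run with the inverse of the additive functional
$\int_0^t\det\nabla F(\X^\kappa_s)\dd s$, is reflecting Brownian motion. If
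$\kappa$ is isotropic, then $\X^\kappa$ itself is reflecting Brownian motion.
\item[(ii)] Let $\kappa_1,\kappa_2$ be isotropic, with $\kappa_1$ of class
$C^2$ and $\kappa_2$ satisfying (\ref{eqn:modulus}). If $\vX^{\kappa_1}$ and
$\vX^{\kappa_2}$ have the same law, then so do $\X^{\kappa_1}$ and
$\X^{\kappa_2}$.
\end{enumerate}
\end{theorem}
\begin{proof}
By the time change theorem \cite[Theorem 6.2.1]{FOT}, the Dirichlet form of
$\vX^\kappa$ in $L^2(\partial D)$ is $\me{\Lambda_\kappa\phi,\phi}$, with
domain $H^{1/2}(\partial D)$; see also \cite{PS2}. Boundary processes with the
same law therefore have the same Dirichlet-to-Neumann map, and (ii) follows
from Theorem~\ref{thm:continuous}.

In (i), the components of $F$ solve (\ref{eqn:con}) with boundary values
$x_j$, so $F$ is the map of Theorem~\ref{thm:measurable}. The time change
leaves the energy unchanged and replaces the symmetrizing measure by
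$\det\nabla F\dd x$. The map $F$ carries this measure to Lebesgue measure, and
since $F_*\kappa=I$ it carries the energy to $\int_D|\nabla u|^2\dd x$. This
is the Dirichlet form of $\X^I$.
\end{proof}

\section{Conclusion}
Although the Calder\'on problem for bounded measurable conductivities has a
negative answer in three dimensions, regularity of one of the two
conductivities restores uniqueness in two settings, in every dimension
$d\geq3$. Among measurable anisotropic conductivities of small contrast, the
only invisible ones are the bi-Lipschitz deformations of the homogeneous body.
Among H\"older continuous isotropic conductivities of any exponent and
contrast, each $C^2$ conductivity is determined by its boundary measurements.

Our method needs the medium to be close to a homogeneous one at all
sufficiently small scales. It does not decide whether a merely measurable,
uniformly elliptic conductivity of large contrast can have the boundary
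process of reflecting Brownian motion without being a deformation of the
identity. That question remains open.

\end{document}
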